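\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\opt}{\mathrm{OPT}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\polylog}{polylog}

\title{Fault-Tolerant Paths and Fixed-Charge Flows ---\\ A Square-Root Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{Fixed-Charge Flow} (FCF) problem one buys a cheapest set of arcs of a capacitated digraph so that $k$ units of flow can be sent from $s$ to $t$. The problem is also known as single-pair capacitated network design. It contains the \emph{Fault-Tolerant Path} (FTP) problem, in which an $s$-$t$ connection must survive the failure of any $k$ vulnerable arcs. The best known approximation ratios for both problems are linear in $k$ or in the number $m$ of arcs. For every fixed $\varepsilon>0$ we give a deterministic polynomial-time algorithm with ratio
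$O(\min\{k^{1/2+\varepsilon}\log^2 m,\ m^{1/2+\varepsilon}\log 2k\})$.
It meets the full demand and violates no capacity, and it extends to flows with arbitrary nondecreasing arc costs. In time $m^{O(\log\log m)}$ the ratio improves to $\sqrt{k}\polylog m$. The exponent $1/2$ of $k$ is optimal, already for FTP on acyclic digraphs, unless 3SAT can be solved in randomized time $2^{n^{4/5+o(1)}}$.
\end{abstract}

\section{Introduction}

The \emph{Minimum-Cost Flow} problem charges for every unit of flow that is sent along an arc. When a network has yet to be built, a different cost model applies: an arc is paid for once, and can then be used up to its capacity. This gives the following classical network design problem.

\begin{framed}
\noindent\begin{tabular}{lp{0.78\linewidth}}
\multicolumn{2}{l}{\textit{Fixed-Charge Flow (FCF)}}\\
\textbf{Instance:} & digraph $D=(V,A)$ with capacities $u\in\mathbb Z_{>0}^A$ and costs $w\in\mathbb Q_{\ge0}^A$, terminals $s,t\in V$, and a demand $k\in\mathbb Z_{>0}$.\\
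\textbf{Task:} & Find a cheapest set $S\subseteq A$ that supports an $s$-$t$ flow of value $k$.
\end{tabular}
\end{framed}

Directed Steiner Tree, non-metric capacitated facility location and the fixed-charge transportation problem are all flow problems with fixed charges. So is the following model of non-uniform faults, studied by Adjiashvili, Hommelsheim, M\"uhlenthaler and Schaudt~\cite{AHMS}.

\begin{framed}
\noindent\begin{tabular}{lp{0.78\linewidth}}
\multicolumn{2}{l}{\textit{Fault-Tolerant Path (FTP)}}\\
\textbf{Instance:} & digraph $D=(V,A)$ with costs $w\in\mathbb Q_{\ge0}^A$, terminals $s,t\in V$, \emph{vulnerable} arcs $M\subseteq A$, and a number $k\ge1$ of faults.\\
\textbf{Task:} & Find a cheapest set $S\subseteq A$ in which $t$ stays reachable from $s$ whenever at most $k$ arcs of $M$ are deleted.
\end{tabular}
\end{framed}

Buying a cheapest augmenting path $k$ times is a $k$-approximation for FCF. To our knowledge, no ratio sublinear in $k$ or in $m=|A|$ has been published for general digraphs, even for FTP. Adjiashvili et al.\ gave a $k$-approximation for FTP. They asked for its true approximability, in particular whether the ratio $k^{\varepsilon}$ known for Directed Steiner Tree can be attained, and for its relation to FCF. We show that for both problems the right ratio is essentially $\sqrt k$.

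\subsection{Results}

Our main result (Theorem~\ref{thm:main} and Corollary~\ref{cor:main}) is a deterministic algorithm for FCF which, for every fixed $\varepsilon>0$, runs in polynomial time and has approximation ratio
\begin{equation}\label{eq:ratio}
O\bigl(\min\{\,k^{1/2+\varepsilon}\log^2 m,\ \ m^{1/2+\varepsilon}\log 2k\,\}\bigr).
\end{equation}
This improves on the ratio $k$ as soon as $k$ exceeds a fixed power of $\log m$. It is sublinear in $m$ for all demands up to $2^{m^{1/2-2\varepsilon}}$. The exponent of the running time is only $O(\log(1/\varepsilon))$, and in time $m^{O(\log\log m)}$ we obtain the ratio $O(\sqrt k\log^2 m\,(\log\log m)^{5/2})$. The guarantee~\eqref{eq:ratio} also holds for FTP, for undirected graphs, and for integral flows in which the cost of an arc is an arbitrary nondecreasing function of its flow.

We complement the algorithm with a lower bound (Theorem~\ref{thm:hard}). Approximating FTP within $\sqrt k/\log^4k$ in time $m^{O(\log\log m)}$ would give a randomized algorithm for 3SAT with running time $2^{n^{4/5}\polylog n}$. The hard instances satisfy $\log m\le\log^5k$, so the two bounds agree on them up to a factor $\polylog k$.

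The algorithm rests on a structural fact about flows (Theorem~\ref{thm:structure}). Decompose an optimal flow into $k$ paths and consider $O(k)$ segments of these paths. Extend the segments backwards until they meet in groups of at least $\Delta$, and do the same forwards. Few segments are extended over any one vertex, and only $O(k^2/\Delta^2)$ pairs of endpoints remain. For $\Delta$ somewhat larger than $\sqrt{kq}$, most segments therefore fall into \emph{bundles} of at least $q$ segments with common endpoints. We show that this can be done along the entire length of the paths at once, while giving up only a few of them. Repeating the procedure with $q$ roughly squared each time yields a nested structure of small depth. We optimize over such structures with a linear program, round its solution, and iterate in the residual network.

\subsection{Related Work}

Goemans et al.~\cite{GGPSTW} observed the ratio $O(\min\{m,k\})$ for capacitated network design. Carr, Fleischer, Leung and Phillips~\cite{CFLP} used knapsack-cover inequalities to obtain a ratio of one plus the size of a largest bond, which is $\Theta(m)$ in general. Chakrabarty, Chekuri, Khanna and Korula~\cite{CCKK} pointed out the lack of an $o(m)$-approximation even in very restricted settings, and showed that the knapsack-cover relaxation has a linear integrality gap already for one pair of terminals. Hajiaghayi, Khandekar, Kortsarz and Nutov~\cite{HKKN} gave an $O(\sqrt{k\log k})$-approximation for a bipartite special case of FCF. Unless NP has quasi-polynomial algorithms, FCF cannot be approximated within $2^{\log^{1-\varepsilon}n}$ in directed graphs~\cite{EKS,CCKK}, and it is Label Cover-hard in undirected graphs as well~\cite{CKLN}. For FTP, exact algorithms for special cases appear in~\cite{AHMS}, and its parameterized complexity is studied in~\cite{BFGM}.

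Without capacities, Directed Steiner Tree with $k$ terminals has a $k^\varepsilon$-approximation~\cite{Zel,Cha}, and Directed Steiner Forest with $k$ pairs has a $k^{1/2+\varepsilon}$-approximation~\cite{CEGS}. These algorithms repeatedly buy a partial solution of small depth and low cost per unit of demand, and we follow the same outline. They rely on partial solutions that consist of trees, which capacities rule out. Theorem~\ref{thm:structure} takes the place of Zelikovsky's height reduction for trees~\cite{Zel}.

Our rounding adapts the analysis of recursive linear programs by exponential moments, as used by Guo et al.~\cite{Guo}, Li, Xu and Zhang~\cite{LXZ}, and Bamas, Li and Rohwedder~\cite{BLR}. We make it deterministic with pessimistic estimators~\cite{Rag}.

The lower bound uses the natural encoding of Smallest $k$-Edge Subgraph as a flow problem. Square-root hardness of that problem is known under average-case conjectures~\cite{MRS,Chl}. To work from a worst-case assumption we start from a construction of Manurangsi~\cite{Man} and subsample it as Chalermsook et al.~\cite{Chal} do. We then subsample once more, using a counting argument in the style of Kleitman and Winston~\cite{KW} and the random-order argument of~\cite{ABW}.

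\subsection{Notation}

Digraphs may have parallel arcs, but have no loops or isolated vertices. We write $n=|V|$ and $m=|A|$, so $n\le 2m$. All instances are assumed to be feasible, and $\opt$ is the optimal cost. The unit vector of an arc $e$ is $\chi^e$, vectors are compared coordinatewise, and $\log$ has base two. Running times omit a factor polynomial in the length of the input. A statement marked $(\ast)$ is proved in the appendix.

\subsection{Organization}

Section~\ref{sec:fcf} treats FCF. We set up the linear program in Section~\ref{sec:lp}, bound its value in Section~\ref{sec:structure} and round it in Section~\ref{sec:round}. Sections~\ref{sec:alg} and~\ref{sec:ext} contain the algorithm and its extensions. Section~\ref{sec:ftp} gives the upper and lower bounds for FTP, and Section~\ref{sec:concl} lists open questions.

\section{Fixed-Charge Flows}\label{sec:fcf}

Fix an integer $h\ge1$, the number of levels, and put $\delta=1/(2^{h+1}-2)$. In Sections~\ref{sec:lp}--\ref{sec:round} we assume $k\ge 8h$.

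\subsection{Links, Bundles and a Linear Program}\label{sec:lp}

Let $K$ be the largest power of two with $K\le k/(8h)$, and let $b$ be the smallest power of two with $b\ge k^{2\delta}$. Define $q_0=1$ and $q_i=\min\{K,\,b\,q_{i-1}^2\}$ for $1\le i\le h$. Then $q_i=\min\{K,b^{2^i-1}\}$, and $q_h=K$ because $b^{2^h-1}\ge k$. Hence
\begin{equation}\label{eq:q}
q_{i-1}\text{ divides }q_i,\qquad
\frac{\sqrt{q_i}}{q_{i-1}}\le\sqrt b\le\sqrt2\,k^{\delta},\qquad
\frac{k}{16h}<q_h\le\frac{k}{8h}.
\end{equation}
At level $i$, flow is moved in portions of $q_i$ units. We describe a way of moving it by a pair $(f,c)\in\mathbb R_{\ge0}^A\times\mathbb R_{\ge0}$, where $f$ is a unit flow and $c$ is a cost per unit.

\begin{definition}\label{def:link}
For $i=0,\dots,h$ and distinct $x,y\in V$, an \emph{$i$-link} from $x$ to $y$ is one of the following.
\begin{itemize}
\item A \emph{plain link} $(\chi^e,\,w_e/q_i)$, where $e$ is an arc from $x$ to $y$ with $u_e\ge q_i$.
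\item If $i\ge1$, a \emph{bundle}, that is, a pair $(f,c)\in P_{i-1}(x,y)$ with $q_if\le u$.
\end{itemize}
Regard the $i$-links as the arcs of an infinite multigraph on $V$, and write $z_a$ for the pair belonging to link $a$. The set $P_i(x,y)$ consists of all sums $\sum_a g_az_a$, where $g$ is a finitely supported nonnegative $x$-$y$ flow of value one in this multigraph. The flow $g$ may contain cycles.
\end{definition}

We use three properties. The first two follow directly from the definition, and the third follows by induction on $i$.
\begin{itemize}
\item[(P1)] $P_i(x,y)$ is convex and contains every $i$-link from $x$ to $y$.
\item[(P2)] $P_i(x,v)+P_i(v,y)\subseteq P_i(x,y)$ for distinct $x,v,y$.
\item[(P3)] If $(f,c)\in P_i(x,y)$, then $f$ is a unit $x$-$y$ flow in $D$ and $\sum_e w_ef_e\le q_ic$.
\end{itemize}
Our linear program is
\begin{equation}\tag{LP}\label{LP}
\min\{\,c:\ (f,c)\in P_h(s,t),\ q_hf\le u\,\}.
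\end{equation}
The bundles from $x$ to $y$ form a convex set, so the flow $g$ in Definition~\ref{def:link} needs at most one bundle per ordered pair of vertices. A \emph{witness} for a point of $P_i(x,y)$ consists of such a flow and, recursively, a witness for each bundle that it uses.

\begin{lemma}[$\ast$]\label{lem:lp}
An optimal solution of~\eqref{LP} and a witness for it can be computed in time $m^{O(h)}$.
\end{lemma}

\subsection{Bundling an Optimal Flow}\label{sec:structure}

A cheapest augmenting path may cost $\opt$ for a single unit of flow. The next theorem shows that~\eqref{LP} does better by a factor of about $\sqrt k$.

\begin{theorem}\label{thm:structure}
\eqref{LP} has a feasible solution with $c=O(h^{3/2}k^{\delta-1/2}\log m)\cdot\opt$.
\end{theorem}

\begin{proof}
Let $S^*$ be an optimal solution. Choose an integral acyclic $s$-$t$ flow of value $k$ in $S^*$ and decompose it into $k$ paths. Order the vertices of these paths topologically, so that $s$ is first and $t$ is last.

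We maintain a family of at most $k$ \emph{routes}. A route is a sequence of \emph{legs} leading from $s$ to $t$. Each leg has a tail $x$, a head $y>x$ and a pair $(f,c)$, and the head of a leg is the tail of the next one. Initially each of the $k$ paths is a route, and each of its arcs $e$ is a leg with pair $(\chi^e,w_e)$. Different routes have separate legs, even on a common arc. We call the initial legs \emph{original}, and the legs produced by the two operations below \emph{composite}. Let $C$ be the sum of $c$ over all composite legs, so initially $C=0$. We maintain the invariant
\begin{equation}\label{eq:inv}
\text{the sum of $f$ over all legs of all routes is at most $u$.}
\end{equation}

The construction has phases $i=1,\dots,h$. At the start of phase $i$, the pair of every leg is an $(i-1)$-link from its tail to its head, and an original leg on $e$ has pair $(\chi^e,w_e/q_{i-1})$. This holds for $i=1$. During phase $i$, a leg is \emph{good} if $q_if\le u$ and \emph{bad} otherwise. The operations are as follows.
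\begin{itemize}
\item \emph{Fusion at $v$.} On one route, replace the leg with head $v$ and the leg with tail $v$ by a single leg, whose pair is the sum of their pairs.
\item \emph{Averaging.} Take at least $q_i$ bad legs with the same tail and the same head, and replace the pair of each of them by the mean of their pairs.
\end{itemize}
Both operations preserve the sum of all pairs, and hence~\eqref{eq:inv}. By (P1) and (P2), the pair of every leg from $x$ to $y$ lies in $P_{i-1}(x,y)$ throughout the phase. By~\eqref{eq:inv}, legs are good after they have been averaged. Finally, $C$ grows by $w_e/q_{i-1}$ for each original leg on an arc $e$ that an operation consumes, and in no other way.

Put
\[
R=\frac{k}{2h},\qquad \Delta=\sqrt{32hkq_i}.
\]
Since $q_i\le k/(8h)$, we have $2k/\Delta\ge1$, and therefore
\begin{equation}\label{eq:classes}
q_i\,(1+2k/\Delta)^2\le q_i\,(4k/\Delta)^2=R.
\end{equation}

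Split the ordered vertex set recursively into halves, down to single vertices. This gives a binary tree of intervals, in which every vertex belongs to at most $\lceil\log n\rceil$ non-leaf intervals. A leg is \emph{inside} an interval if both of its ends are. We process the non-leaf intervals $J$, children before parents, in three steps.
\begin{enumerate}
\item Go through $v\in J\setminus\{s\}$ in decreasing order. If fewer than $\Delta$ bad legs inside $J$ have tail $v$, fuse each of them with its predecessor on its route.
\item Go through $v\in J\setminus\{t\}$ in increasing order. If fewer than $\Delta$ bad legs inside $J$ have head $v$, fuse each of them with its successor on its route.
\item For all $x,y\in J$ with at least $q_i$ bad legs from $x$ to $y$, average all of these legs.
\end{enumerate}
A fused leg may cease to be inside $J$. It is then left to an ancestor of $J$.

\begin{claim}\label{cl:few}
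Right after $J$ is processed, at most $R$ bad legs are inside $J$.
\end{claim}
\begin{proof}
We use induction on the tree, noting that no leg is inside a leaf. Let $J_1,J_2$ be the children of $J$. Every leg that is created or changed while an interval is processed has an end in that interval, so it is not inside any disjoint interval. Thus, when we start on $J$, there are still at most $R$ bad legs inside each of $J_1$ and $J_2$. Every other leg inside $J$ leads from $J_1$ to $J_2$, and each route has at most one such leg. So at most $k+2R\le2k$ bad legs are inside $J$. This number does not grow in Steps~1 and~2, since each fusion removes a bad leg inside $J$ and creates only one leg.

After Step~1 has treated $v$, the number of bad legs inside $J$ with tail $v$ is either zero or at least $\Delta$. Later fusions in Step~1 take place at smaller vertices, and neither remove nor create a leg with tail $v$. Hence, after Step~1, the bad legs inside $J$ have at most $1+2k/\Delta$ distinct tails, where the extra one accounts for $s$. By symmetry, after Step~2 they have at most $1+2k/\Delta$ distinct heads. Step~2 adds no new tail, because each leg that it creates inherits the tail of a bad leg inside $J$. Step~3 leaves fewer than $q_i$ bad legs for each combination of a tail and a head. The claim follows from~\eqref{eq:classes}.
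\end{proof}

\begin{claim}\label{cl:cost}
Phase $i$ increases $C$ by at most $40\sqrt h\,k^{1/2+\delta}\lceil\log n\rceil\cdot\opt$.
\end{claim}
\begin{proof}
Fix an arc $e\in S^*$ from $x$ to $y$. At most $2\Delta\lceil\log n\rceil$ fusions take place at any one vertex. Only fusions at $x$ or $y$ consume original legs on $e$, and each consumes at most one. Averaging consumes such legs only if they are bad, that is, if $u_e<q_i$. In that case there are fewer than $q_i\le\Delta$ of them, by~\eqref{eq:inv}. In total, at most $5\Delta\lceil\log n\rceil$ original legs on $e$ are consumed, and each adds $w_e/q_{i-1}$ to $C$. By~\eqref{eq:q}, we have $\Delta/q_{i-1}\le8\sqrt h\,k^{1/2+\delta}$. Now sum over $e\in S^*$.
\end{proof}

To end the phase, delete every route that still has a bad leg. By Claim~\ref{cl:few} for the root interval, at most $R$ routes are deleted. Every remaining composite leg is good, so it is a bundle of level $i$. Every remaining original leg lies on an arc $e$ with $u_e\ge q_i$. We change its pair to the plain $i$-link $(\chi^e,w_e/q_i)$ and continue to call it original. These changes preserve~\eqref{eq:inv}, do not increase $C$, and establish the conditions for the next phase.

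After phase $h$, there remain $k'\ge k-hR=k/2$ routes. Add up the pairs along each route, and let $(f,c)$ be the mean of the $k'$ sums. Then $(f,c)\in P_h(s,t)$ by (P1) and (P2), and $q_hf\le k'f\le u$ by~\eqref{eq:inv}. The original legs of one route contribute at most $\opt/q_h$ to its cost. By Claim~\ref{cl:cost} and~\eqref{eq:q},
\[
c\le\frac{2C}{k}+\frac{\opt}{q_h}
\le\Bigl(80h^{3/2}k^{\delta-1/2}\lceil\log n\rceil+\frac{16h}{k}\Bigr)\opt.\qedhere
\]
\end{proof}

\subsection{Rounding}\label{sec:round}

To turn a point of $P_i(x,y)$ into a set of arcs, we select one path of $i$-links. We buy its plain links, and we round each of its bundles $q_i/q_{i-1}$ times at level $i-1$. These copies should not overload any arc by much. We keep track of the loads on an exponential scale. Let
\[
\gamma_i=\frac1{h+1-i}\quad(0\le i\le h),\qquad \lambda=\ln(1+\gamma_0)\ge\frac1{h+2}.
\]
A vector $\psi\in\mathbb Q_{\ge0}^A$ \emph{carries $q$ from $x$ to $y$} if every $x$-$y$ cut has capacity at least $q$ under the capacities $u_e\ln(1+\psi_e)/\lambda$.

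\begin{lemma}[$\ast$]\label{lem:round}
Given $(f,c)\in P_i(x,y)$ with a witness, and prices $p\in\mathbb Q_{\ge0}^A$, one can compute in time $m^{O(h)}k^{O(1)}$ a vector $\psi$ that carries $q_i$ from $x$ to $y$ and satisfies
\begin{equation}\label{eq:round}
w(\supp\psi)+\sum_{e}p_e\psi_e\ \le\ q_i\Bigl(c+\gamma_i\sum_e p_e\frac{f_e}{u_e}\Bigr).
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:partial}
Let $\beta=(h+2)\ln(1+2m)$. Given a feasible solution $(f,c)$ of~\eqref{LP} with a witness, one can compute in time $m^{O(h)}k^{O(1)}$ a set $S\subseteq A$ with $w(S)\le2q_hc$ that supports an $s$-$t$ flow of value $\lceil q_h/\beta\rceil$.
\end{proposition}

\begin{proof}
If $c=0$, take $S=\supp f$. By (P3) it has cost zero and supports the flow $q_hf$. Otherwise, apply Lemma~\ref{lem:round} with $i=h$ and $p_e=q_hc/m$ for all $e$, and take $S=\supp\psi$. Since $\gamma_h=1$ and $q_hf\le u$, the right-hand side of~\eqref{eq:round} is at most $2q_hc$. Hence $w(S)\le2q_hc$, and $\psi_e\le2m$ for every $e$. The capacity $u_e\ln(1+\psi_e)/\lambda$ is therefore at most $\beta u_e$ on $S$ and zero elsewhere. So every $s$-$t$ cut of $(V,S)$ has $u$-capacity at least $q_h/\beta$, and this capacity is an integer.
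\end{proof}

\subsection{The Approximation Algorithm}\label{sec:alg}

Let $F$ be an integral $s$-$t$ flow of value $k-r$ with $F\le u$. Its \emph{residual instance} has demand $r$ and two arcs for each $e\in A$: a forward copy of capacity $u_e-F_e$ and cost $w_e$, and a reversed copy of capacity $F_e$ and cost zero. Arcs of capacity zero are omitted. We need two standard facts.
\begin{itemize}
\item[(R1)] The optimum of the residual instance is at most $\opt$. Indeed, if $F^*$ is a flow of value $k$ in an optimal solution, then $F^*-F$ defines a residual flow of value $r$ that uses the forward copy of $e$ only if $F^*_e>0$.
\item[(R2)] Augmenting $F$ by a residual flow within a set $S$ increases $w(\supp F)$ by at most the cost of $S$. Indeed, an arc can enter the support only through its forward copy.
\end{itemize}

\begin{algorithm}[ht]
\caption{Approximation algorithm for FCF with small demand}\label{alg}
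\begin{algorithmic}[1]
\STATE $F\leftarrow0$, $r\leftarrow k$
\WHILE{$r>0$}
\STATE Form the residual instance of $F$; the parameters $q_h$ and $\beta$ below refer to it
\IF{$r<8h$}
\STATE Let $S$ be a cheapest $s$-$t$ path in it, and let $a\leftarrow1$
\ELSE
\STATE Solve~\eqref{LP} for it, compute $S$ by Proposition~\ref{prop:partial}, and let $a\leftarrow\lceil q_h/\beta\rceil$
\ENDIF
\STATE Augment $F$ by an integral flow of value $a$ within $S$, and let $r\leftarrow r-a$
\ENDWHILE
\RETURN $\supp F$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $h\ge1$, $\delta=1/(2^{h+1}-2)$ and $\mu=\min\{k,m\}$. There is a deterministic algorithm for FCF with running time $m^{O(h)}$ and approximation ratio
\[
O\bigl(h^{5/2}\,\mu^{1/2+\delta}\,\log^2m\,\log(2k/\mu)\bigr).
\]
\end{theorem}

\begin{proof}
Suppose first that $k<4m$, and run Algorithm~\ref{alg}. Every iteration has $1\le a\le r$, so the algorithm returns a feasible solution in time $m^{O(h)}$. Consider an iteration with demand $r\ge8h$. By Proposition~\ref{prop:partial}, the set $S$ costs at most $2\beta ac$. By Theorem~\ref{thm:structure} and (R1), this is at most
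\[
\alpha\,\frac{a}{\sqrt r}\,\opt,\qquad\text{where }\alpha=O(h^{5/2}k^{\delta}\log^2m).
\]
The same bound holds for $r<8h$, since then $S$ costs at most $\opt\le\sqrt{8h/r}\,\opt$. We have $a/\sqrt r\le\sum_{j=r-a+1}^{r}j^{-1/2}$. By (R2), the total cost is at most
\[
\alpha\,\opt\sum_{j=1}^kj^{-1/2}\le2\alpha\sqrt k\,\opt.
\]

Now let $k\ge4m$. Start with the zero flow, and repeat the following while the residual demand $r$ is at least $4m$. Put $\sigma=\lfloor r/(4m)\rfloor\ge r/(8m)$. Divide all residual capacities by $\sigma$ and round them down. There are at most $2m$ residual arcs, so every $s$-$t$ cut of an optimal residual solution retains capacity at least $r/\sigma-2m\ge2m$. The scaled instance with demand $2m$ thus has optimum at most $\opt$. Algorithm~\ref{alg} solves it at cost $O(h^{5/2}m^{1/2+\delta}\log^2m)\,\opt$. Multiply the resulting flow by $\sigma$ and augment by it. This lowers $r$ by $2m\sigma\in[r/4,r/2]$. After $O(\log(2k/m))$ repetitions we have $r<4m$, and one more run of Algorithm~\ref{alg} on the residual instance completes the flow.
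\end{proof}

\begin{corollary}\label{cor:main}
For every fixed $\varepsilon>0$, FCF admits a deterministic polynomial-time algorithm with ratio~\eqref{eq:ratio}. It also admits a deterministic algorithm with running time $m^{O(\log\log m)}$ and ratio $O(\sqrt k\log^2m\,(\log\log m)^{5/2})$.
\end{corollary}

\begin{proof}
Note that $\sqrt\mu\log(2k/\mu)=O(\sqrt k)$. For the first statement, take the least $h$ with $\delta\le\varepsilon/2$. For the second, assume $m\ge4$ and take $h=\lceil\log\log m\rceil$. Then $\delta\le1/\log m$, so $\mu^\delta\le2$.
\end{proof}

\subsection{Undirected Graphs and General Costs}\label{sec:ext}

An undirected edge can be replaced by two opposite arcs of the same cost and capacity. The optimum does not change, because an acyclic flow uses at most one of the two. Several sources and sinks with prescribed supplies and demands are handled by adding a common source and a common sink; then $k$ is the total demand. The shape of the cost function can be arbitrary as well.

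\begin{corollary}[$\ast$]\label{cor:general}
Suppose that each arc $e$ has a nondecreasing cost function $\varphi_e\colon\{0,\dots,k\}\to\mathbb Z_{\ge0}\cup\{\infty\}$ with $\varphi_e(0)=0$, which can be evaluated in polynomial time. For every fixed $\varepsilon>0$, the minimum of $\sum_e\varphi_e(F_e)$ over all integral $s$-$t$ flows $F$ of value $k$ can be approximated within~\eqref{eq:ratio} in polynomial time.
\end{corollary}

This includes the usual model in which an arc has both a fixed charge and a cost per unit.

\section{Fault-Tolerant Paths}\label{sec:ftp}

\subsection{Approximation Algorithms}

A set $S$ is feasible for FTP exactly if every $s$-$t$ cut of $(V,S)$ contains an arc outside $M$ or at least $k+1$ arcs of $M$. As observed in~\cite{AHMS}, this says that $S$ supports a flow of value $k+1$ when the arcs of $M$ have capacity one and all others have capacity $k+1$. We may assume $k\le m$. Corollary~\ref{cor:main} gives the following.

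\begin{corollary}\label{cor:ftp}
For every fixed $\varepsilon>0$, FTP on directed or undirected graphs admits a deterministic polynomial-time $O(\min\{k^{1/2+\varepsilon}\log^2m,\ m^{1/2+\varepsilon}\})$-approximation algorithm. In time $m^{O(\log\log m)}$ it can be approximated within $\sqrt k\polylog m$.
\end{corollary}

\subsection{Approximation Hardness}\label{sec:hard}

We use graphs that either contain a large clique or have only sparse small subgraphs. Their edges become free vulnerable arcs, and their vertices become arcs of unit cost that cannot fail. With a clique, $O(\sqrt k)$ vertices suffice to collect $k+1$ edges. Without one, nearly $k$ vertices are needed.

\begin{theorem}[$\ast$]\label{thm:hard}
Suppose that an algorithm with running time $m^{O(\log\log m)}$ approximates FTP within $\sqrt k/\log^4k$, for all sufficiently large $k$, on acyclic instances with costs in $\{0,1\}$ and $\log m\le\log^5k$. Then 3SAT with $n$ clauses has a bounded-error randomized algorithm with running time $2^{n^{4/5}\polylog n}$.
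\end{theorem}

The conclusion contradicts the randomized form of the \emph{Almost-Exponential Time Hypothesis}~\cite{Man}, which excludes running time $2^{n^{1-\gamma}}$ for 3SAT for every $\gamma>0$. Under this hypothesis, neither FTP nor FCF has a polynomial-time algorithm with ratio $k^{1/2-\varepsilon}\polylog m$. In particular, the ratio $k^\varepsilon$ asked for in~\cite{AHMS} is not attainable.

\section{Conclusions and Future Work}\label{sec:concl}

We showed that fixed-charge flows, and with them fault-tolerant paths, can be approximated within roughly the square root of the demand, and that this dependence on the demand is conditionally optimal in digraphs.

Several questions remain. We do not know whether the factor $\log^2m$ can be removed; this matters when $k$ is polylogarithmic in $m$. Our bound in terms of $m$ contains a factor $\log 2k$, and we do not claim that its exponent $1/2$ is optimal. The lower bound uses directions, so undirected graphs may allow a smaller exponent of $k$. Finally, it would be interesting to extend Theorem~\ref{thm:structure} to many terminal pairs, where the paths have no common topological order.

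\appendix

\section{Proofs Omitted from Section~\ref{sec:fcf}}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
We define a homogeneous linear system $\Sigma_i(x,y)$ in nonnegative variables, with distinguished variables $(\nu,f,c)$. It has a variable $g_e$ for each arc with $u_e\ge q_i$. If $i\ge1$, it also has, for each ordered pair $a=(x',y')$ of distinct vertices, a fresh copy of $\Sigma_{i-1}(x',y')$ with distinguished variables $(g_a,f^a,c^a)$. Its constraints say that the $g_e$ and $g_a$ together form an $x$-$y$ flow of value $\nu$, and that
\[
q_if^a\le g_au\ \text{ for all }a,\qquad
(f,c)=\sum_eg_e\,(\chi^e,w_e/q_i)+\sum_a(f^a,c^a).
\]
We claim that the solutions with $\nu=1$ project onto $P_i(x,y)$, and use induction on $i$. A witness gives a solution by scaling the solution for each bundle $a$ by $g_a$. Conversely, consider a solution. If $g_a>0$, then $(f^a,c^a)/g_a$ is a bundle. If $g_a=0$, then $f^a=0$. All arc variables within that copy then vanish, so $c^a=0$ and the copy can be ignored. This proves the claim and yields a witness.

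Thus~\eqref{LP} amounts to minimizing $c$ over $\Sigma_h(s,t)$ with $\nu=1$ and $q_hf\le u$. This system has $n^{O(h)}m$ variables and constraints.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
We use induction on $i$. Write $\Lambda(f,c)$ for the right-hand side of~\eqref{eq:round}. It is linear in $(f,c)$ and nonnegative on links. We first treat single $i$-links and then general points of $P_i(x,y)$. For $i=0$ there are no bundles, so that case needs no induction hypothesis.

\emph{Plain links.} For the link $(\chi^e,w_e/q_i)$, set $\psi=(\gamma_0q_i/u_e)\chi^e$. Since $q_i\le u_e$, concavity gives $\ln(1+\psi_e)\ge\lambda q_i/u_e$. Hence $\psi$ carries $q_i$ from the tail of $e$ to its head. Inequality~\eqref{eq:round} holds because $\gamma_0\le\gamma_i$.

\emph{Bundles.} Let $(f,c)\in P_{i-1}(x,y)$ with $q_if\le u$. Put $d=q_i/q_{i-1}$ and $a_e=\gamma_{i-1}q_{i-1}f_e/u_e$. For $j=1,\dots,d$ in turn, let $\psi^j$ be the vector given by the induction hypothesis for $(f,c)$ and the prices
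\[
p^j_e=p_e\,(1+a_e)^{d-j}\prod_{l<j}(1+\psi^l_e).
\]
Define $\psi$ by $1+\psi_e=\prod_{j=1}^d(1+\psi_e^j)$. The capacities defined by $\psi$ are the sums of those defined by the $\psi^j$. So $\psi$ carries $dq_{i-1}=q_i$ from $x$ to $y$.

Let $\Phi_j=\sum_ep_e(1+a_e)^{d-j}\prod_{l\le j}(1+\psi^l_e)$. Inequality~\eqref{eq:round} for $\psi^j$ gives
\[
\Phi_j-\Phi_{j-1}=\sum_ep^j_e(\psi^j_e-a_e)\le q_{i-1}c-w(\supp\psi^j).
\]
Summing over $j$ and using $\supp\psi=\bigcup_j\supp\psi^j$, we get
\[
w(\supp\psi)+\sum_ep_e\psi_e\le q_ic+\sum_ep_e\bigl((1+a_e)^d-1\bigr).
\]
Let $\xi_e=q_if_e/u_e$, which lies in $[0,1]$. By convexity of the exponential function, and since $\exp(\gamma_{i-1})\le1/(1-\gamma_{i-1})=1+\gamma_i$,
\[
(1+a_e)^d-1\le\exp(\gamma_{i-1}\xi_e)-1\le\xi_e\bigl(\exp(\gamma_{i-1})-1\bigr)\le\gamma_i\xi_e.
\]
This proves~\eqref{eq:round} for bundles.

\emph{General points.} Let $(f,c)=\sum_ag_az_a$ as in the witness, and give link $a$ the length $\Lambda(z_a)$. The flow $g$ decomposes into cycles and $x$-$y$ paths, the latter of total weight one. Hence a shortest $x$-$y$ path in the support of $g$ has length at most $\Lambda(f,c)$. Round each of its fewer than $n$ links as above, with the prices $p$, and let $\psi$ be the sum of the resulting vectors. The left-hand side of~\eqref{eq:round} is subadditive, so~\eqref{eq:round} holds. Every $x$-$y$ cut separates the tail of some link of the path from its head, and $\psi$ dominates the vector of that link. Hence $\psi$ carries $q_i$ from $x$ to $y$.

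\emph{Running time.} A call at level $i$ makes at most $nq_i/q_{i-1}$ calls at level $i-1$, so there are at most $(h+1)n^hq_h$ calls. By induction, each $\psi_e$ computed at level $i$ is a polynomial in $\gamma_0/u_e$ of degree at most $q_i$, whose coefficients are integers with $O((i+1)q_i\log(nk))$ bits. Each price is an initial price multiplied by at most $hq_h$ factors of the form $1+\psi_e$ or $1+a_e$. All numbers therefore have length polynomial in $k$ and the size of the input, including the witness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
By binary search, find the least $B$ for which the capacities $\max\{x:\varphi_e(x)\le B\}$ admit a flow of value $k$. Then $B\le\opt\le mB$. If $B=0$ we are done. Otherwise, let $L=\lceil2\log m\rceil$. For $0\le j\le L$, put $\theta_j=2^jB/m$ and $\tau_{e,j}=\max\{x:\varphi_e(x)\le\theta_j\}$.

Replace each arc $e$ by blocks $0,\dots,L$ in series. Block $j$ has a free arc of capacity $\tau_{e,j}$, omitted if this capacity is zero. For $j<L$ it also has a parallel arc of capacity $k$ and cost $\theta_{j+1}$. An optimal flow fits into the new network, since $\opt\le\theta_L$. The cheapest way to send $x\le\tau_{e,L}$ units through the blocks of $e$ costs
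\[
\varphi'_e(x)=\sum_{j<L:\ \theta_j<\varphi_e(x)}\theta_{j+1},
\]
and this satisfies $\varphi_e(x)-B/m\le\varphi'_e(x)\le4\varphi_e(x)$. A $\rho$-approximate solution of the new FCF instance thus yields an integral flow of cost at most $4\rho\,\opt+B\le(4\rho+1)\opt$. The instance has $O(m\log m)$ arcs, so Corollary~\ref{cor:main} with $\varepsilon/2$ gives the result.
\end{proof}

\section{Proofs Omitted from Section~\ref{sec:hard}}

We use two published results. Call a 3SAT formula \emph{$(\eta,g)$-far} if every variable occurs in at least one and at most $g$ clauses, and no assignment satisfies more than a $1-\eta$ fraction of the clauses.
\begin{itemize}
\item[(F1)] (Dinur~\cite{Din}.) There are constants $\eta,g>0$ and a polynomial-time reduction that maps a 3SAT formula with $n_0$ clauses to one with at most $n_0\polylog n_0$ clauses. Satisfiable formulas are mapped to satisfiable ones, and unsatisfiable formulas to $(\eta,g)$-far ones.
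\item[(F2)] (Manurangsi~\cite[Section~3]{Man}.) For all $\eta,g>0$ there are $\zeta,C_0>0$ with the following property. From a 3SAT formula $\phi$ on $n$ variables and an integer $\ell\in[C_0n^{3/4},n/2]$ one can construct a simple graph $G$ on $N=2^\ell\binom n\ell$ vertices, in time polynomial in $N$ and the length of $\phi$. If $\phi$ is satisfiable, then $G$ has a clique on $\binom n\ell$ vertices. If $\phi$ is $(\eta,g)$-far, then for every $r$ the number of copies of $K_{r,r}$ in $G$ is at most
$2^{4n}\bigl(2^{-\zeta\ell^2/n}\binom n\ell\bigr)^{2r}$.
\end{itemize}

\begin{lemma}\label{lem:count}
In a graph with at most $N$ vertices and no subgraph $K_{r,r}$, the number of $v$-element vertex sets that induce minimum degree at least $d$ is at most $(r\,v^r\,N^{r/d})^v$.
\end{lemma}

\begin{proof}
Order such a set at random, and call a vertex a \emph{seed} if fewer than $r$ of its neighbours precede it. Each vertex is a seed with probability at most $r/d$, so some order has at most $rv/d$ seeds. Every other vertex is a common neighbour of $r$ earlier vertices, and any $r$ vertices have at most $r-1$ common neighbours in the whole graph. To encode the set, state for each position either that it holds a seed, or $r$ earlier positions and the rank of its vertex among their common neighbours. There are at most $1+(r-1)v^r\le rv^r$ options per position. Then list the seeds, for which there are at most $N^{rv/d}$ options.
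\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Given a formula with $n_0$ clauses, apply (F1). Let $\phi$ be the result and $n\le n_0\polylog n_0$ its number of variables. We may assume that $n$ is large. Apply (F2) with $\ell=\lceil n^{4/5}\rceil$, so that $\log N=O(n^{4/5}\log n)$. Put
\[
\omega=\frac{\zeta\ell^2}{2n},\qquad
r=\Bigl\lceil\frac{5n}{2\omega}\Bigr\rceil,\qquad
d=\Bigl\lceil\frac{2r\log N}{\omega}\Bigr\rceil,\qquad
\kappa=2^{\lceil n^{1/6}\rceil}.
\]
Then $\omega=\Theta(n^{3/5})$, $r=\Theta(n^{2/5})$, $d=O(n^{3/5}\log n)$ and $r\log\kappa=o(\omega)$. Keep each vertex of $G$ independently with probability $2^\omega/\binom n\ell$ to obtain $G_1$. Then keep each vertex of $G_1$ independently with probability $4\kappa2^{-\omega}$ to obtain $G_2$. Both probabilities are less than one.

Suppose that $\phi$ is satisfiable. The number of vertices of the clique from (F2) that survive in $G_2$ is binomial with mean $4\kappa$. By Chebyshev's inequality, $G_2$ has a clique on $2\kappa$ vertices with probability at least $1-1/\kappa$.

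Suppose that $\phi$ is $(\eta,g)$-far. The expected number of copies of $K_{r,r}$ in $G_1$ is at most $2^{4n-2r\omega}\le2^{-n}$. Condition on an outcome $G_1$ without such a copy. We have $N^{r/d}\le2^{\omega/2}$. By Lemma~\ref{lem:count}, the expected number of nonempty sets of at most $\kappa^2$ vertices of $G_2$ that induce minimum degree at least $d$ is at most
\[
\sum_{v\ge1}\bigl(4\kappa2^{-\omega}\cdot r\kappa^{2r}\cdot2^{\omega/2}\bigr)^v=o(1).
\]
If there is no such set, then repeatedly deleting a vertex of minimum degree shows that
\begin{equation}\label{eq:sparse}
\text{any $v\le\kappa^2$ vertices of $G_2$ span at most $dv$ edges.}
\end{equation}
So~\eqref{eq:sparse} holds with probability $1-o(1)$.

If $G_2$ has fewer than $\kappa^2$ edges, it has no clique on $2\kappa$ vertices, and we answer ``unsatisfiable''. Otherwise we build a feasible acyclic instance of FTP with $k=\kappa^2-1$. For each vertex $x$ of $G_2$, create vertices $x^-,x^+$ and arcs $sx^-$ and $x^+t$ of cost one, which are not vulnerable. For each edge $xy$, create vulnerable arcs $x^-y^+$ and $y^-x^+$ of cost zero. We may assume that a solution contains all free arcs. It is then feasible exactly if there are at least $\kappa^2$ arcs $x^-y^+$ for which it contains both $sx^-$ and $y^+t$.

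A clique on $2\kappa$ vertices, split into two halves, gives a solution of cost $2\kappa$. Under~\eqref{eq:sparse}, a solution of cost $v\le\kappa^2$ satisfies $2dv\ge\kappa^2$, so $\opt\ge\kappa^2/(2d)$. The ratio between the two cases is at least $\kappa/(4d)$. Since $\log k\ge n^{1/6}$, we have $4d<n^{2/3}\le\log^4k$, so this ratio exceeds $\sqrt k/\log^4k$. Moreover, $\log m=O(\log N)$ is at most $n^{5/6}\le\log^5k$. The assumed algorithm therefore distinguishes the two cases. The total running time is $N^{O(\log\log N)}\le2^{n_0^{4/5}\polylog n_0}$.
\end{proof}

\end{document}
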